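\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,hyperref}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\newcommand{\tO}{\tilde{O}}
\newcommand{\up}{\mathrm{up}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\scale}{\mathrm{sc}}
\newcommand{\Find}{\mathsf{Find}}

\title{Optimal Local Algorithms for Spanners in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A local algorithm for spanners is given an edge of a large graph. After a few probes to the graph, it must decide whether the edge belongs to one fixed sparse subgraph that approximately preserves distances. Every $n$-vertex graph has a subgraph with $O(n^{1+1/k})$ edges and stretch $2k-1$. In general graphs, local algorithms that achieve this tradeoff (up to polylogarithmic factors) with $o(n)$ probes were known only for $k\le 3$.

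For every $k$ above an absolute constant, we give a local algorithm with stretch $2k-1$ that keeps $\tO(n^{1+1/k})$ edges in expectation and makes $\tO(n^{1-1/k})$ probes. It works on every graph, with no assumption on degrees or expansion. For the finitely many remaining values of $k$ we obtain the same size and probe bounds with constant stretch. For every $k$, the number of probes is optimal up to polylogarithmic factors, even if the subgraph is only required to preserve connectivity.
\end{abstract}

\section{Introduction}
A sparse subgraph can often stand in for a large graph, but computing it may be as expensive as the task it was meant to simplify. Levi, Ron and Rubinfeld~\cite{LRR} asked whether one can instead provide fast \emph{access} to such a subgraph. Given an edge, the algorithm inspects a small part of the input and decides whether the edge is kept, and all its decisions must agree with a single subgraph. They studied the preservation of connectivity, and gave algorithms for bounded-degree expanders and for minor-free graphs. Among the other properties one would like to preserve, they named distances.

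A subgraph $G'$ of $G$ is a \emph{spanner} with \emph{stretch} $\sigma$ if the endpoints of every edge of $G$ are at distance at most $\sigma$ in $G'$~\cite{PS}. Every $n$-vertex graph has a spanner with stretch $2k-1$ and $O(n^{1+1/k})$ edges~\cite{ADDJS}, and this is the best possible under Erd\H{o}s' girth conjecture~\cite{Erd}. We ask how many probes are needed to access such a spanner in an arbitrary graph. We use the model in which this question was studied in~\cite{PRVY,ACLP}.

\begin{defn}\label{def:lca}
A \textsf{local subgraph algorithm} is given $n$, a random string, and access to a simple graph $G=([n],E)$, whose incidence lists are in arbitrary order. It may make three kinds of \emph{probes}. A \emph{degree} probe returns $\deg(v)$. A \emph{neighbor} probe returns the $i$th entry in the list of $v$, if there is one. An \emph{adjacency} probe returns the position of $v$ in the list of $u$, or reports that they are not adjacent.

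On a \emph{query} $e\in E$ the algorithm answers YES or NO. It uses the same random string for all queries and keeps no state between them. Let $G'=([n],E')$ consist of the edges on which it answers YES.
\begin{itemize}
\item The \emph{probe complexity} is the worst-case number of probes per query.
\item The \emph{size} is the maximum, over inputs, of the expectation of $|E'|$.
\item The algorithm has \emph{stretch} $\sigma$ if $G'$ has stretch $\sigma$ for every input and every random string.
\end{itemize}
\end{defn}

\subsection{Our results}
Our main result (Theorem~\ref{thm:main}) is a local subgraph algorithm for general graphs with
\[
\text{stretch } 2k-1,\qquad \text{size } \tO(n^{1+1/k}),\qquad \text{probe complexity } \tO(n^{1-1/k}),
\]
for every $k_0\le k\le\log n$, where $k_0$ is an absolute constant. For $2\le k<k_0$ the same size and probe bounds hold with stretch $O(k)$.

A short argument (Theorem~\ref{thm:lb}) shows that any algorithm that preserves connectivity with $q$ probes has size $\Omega(n^2/q)$. Hence the probe complexity of spanners with $\tO(n^{1+1/k})$ edges and stretch $O(k)$ is $\tilde\Theta(n^{1-1/k})$ for every $2\le k\le\log n$. For $k\ge k_0$, stretch $2k-1$ costs no more than connectivity alone, up to polylogarithmic factors.

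These upper bounds were known for $k=2,3$~\cite{ACLP}. For general $k$, the best previous local algorithm has stretch $O(k^2)$ and makes $\tO(n^{2/3}\Delta^2)$ probes on graphs of maximum degree $\Delta$~\cite{ACLP}. This exceeds $n$ once $\Delta>n^{1/6}$. To our knowledge, for $k\ge4$ no algorithm of size $\tO(n^{1+1/k})$ making $o(n)$ probes was known for general graphs, with any stretch.

The result has two limitations. First, the constant is large: our proof gives $k_0=10^5$, and we leave open whether the stretch can be made exactly $2k-1$ for $4\le k<k_0$. Second, we bound the number of probes, and claim no sublinear bound on running time.

\subsection{Our algorithms}
Let $D=n^{1/k}$. We may keep about $nD$ edges and make about $T=n/D$ probes. One algorithm handles the edges whose endpoints both have degree $D^{O(1)}$, and another handles the rest.

\subsubsection{The \textsf{Cell-Pairs} algorithm (for low degrees)}
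\paragraph{The clusters.}
We run the clustering of Baswana and Sen~\cite{BS} for about $k/2$ levels. It then suffices to keep one edge between each pair of adjacent clusters. A cluster has roughly $\sqrt n$ vertices, and finding the center of one vertex takes roughly $\sqrt n$ probes. Listing a cluster by testing each of its members is therefore too expensive.

\paragraph{The local algorithm.}
We list only a piece of the cluster as it was $t$ levels earlier, which is cheaper by a factor of $D^{2t}$. The radius-$t$ neighborhood of this piece contains all the vertices that later join through it, and possibly many others. Among the edges between two such neighborhoods, we test only a few that follow the queried edge in a fixed order. The queried edge is dropped if one of them can replace it.

\subsubsection{The \textsf{Center-Tours} algorithm (for high degrees)}
\paragraph{Centers.}
Vertices of degree about $s$ can be covered by $\tO(n/s)$ stars around random centers. However, a center may have degree far above $s$, which makes its star expensive to list. So each vertex first moves repeatedly to a random neighbor of much larger degree. It stops at a vertex that has many neighbors of degree at most the $6/5$ power of its own, and takes its centers from there.

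\paragraph{Tours.}
Each center has a \emph{tour}, which runs through the edges of all the vertices assigned to it. A single tour may be very long, but the total cost of all tours is small. To look for a replacement for an edge, we resume the tour at that edge and follow it for about $T$ probes. This handles the centers that have few neighboring centers.

\paragraph{Leaders.}
A center with many neighboring centers is next to one of a few random \emph{leaders}. The tours of all the leaders together cost only $\tO(T)$ probes, so every query can run all of them. There are so few leaders that a small random sample of edges provides short detours for almost all the remaining edges.

\subsubsection{A comparison of the two algorithms}
Neither algorithm tries to find a canonical edge between two clusters. Both make a bounded search for a later edge of the same class, and keep the queried edge if the search fails. The last edge of each class is kept, so detours do not compound. Failed searches within a class examine disjoint parts of a list, so their number is bounded by the \emph{total} cost of the lists. This is why we need no bound on the cost of an individual list.

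The algorithms differ in what they can afford to lose. The first loses powers of the degree in its probe complexity and nothing in stretch. The second loses only polylogarithmic factors in probes, but loses a constant factor in stretch. On edges with an endpoint of degree at least $\Delta$ its stretch is $O(\log n/\log\Delta)$, which is below $2k-1$ when $\Delta$ is a large enough constant power of $D$.

\subsection{Related work}
The closest works are those of Parter, Rubinfeld, Vakilian and Yodpinyanee~\cite{PRVY} and of Arviv, Chung, Levi and Pyne~\cite{ACLP}. For $k=2,3$, the former obtain stretch $2k-1$ and size $\tO(n^{1+1/k})$ with $\tO(n^{1-1/(2k)})$ probes, and the latter reduce this to $\tO(n^{1-1/k})$. For general $k$ they obtain stretch $O(k^2)$ with $\tO(n^{2/3}\Delta^4)$ and $\tO(n^{2/3}\Delta^2)$ probes, respectively. On graphs of small degree these algorithms use fewer probes than ours, at the price of larger stretch. A lower bound of $\Omega(\min\{\sqrt n,n^2/m\})$ for keeping $o(m)$ of the $m$ edges is proved in~\cite{PRVY}. We borrow two ideas from these papers: representing a vertex by a sampled neighbor of high degree, and searching only a portion of a long list.

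\subsubsection{Sparse spanning graphs}
For connected subgraphs with $(1+\epsilon)n$ edges in bounded-degree graphs, a lower bound of $\Omega(\sqrt n)$ was proved in~\cite{LRR}. Lenzen and Levi~\cite{LL} gave an algorithm with $\tO(n^{2/3})$ probes. Both papers cut large clusters into pieces that can be listed, as we do in Section~\ref{sec:low}. Epstein~\cite{Eps} studies connectivity in graphs of unbounded degree, and Peng and Wang~\cite{PW} study exact spanning trees of expanders.

\subsubsection{Other related algorithms}
Local computation algorithms were defined in~\cite{RTVX,ARVX}. Bodwin and Fleischmann~\cite{BF} allow a preprocessing phase. They use edge sampling to build adjacency oracles for spanning subgraphs in near-linear time in $n$, and for spanners in time superlinear in $n$. Our Lemma~\ref{lem:sample} applies the sampling argument of Karger, Klein and Tarjan~\cite{KKT} to the greedy spanner of~\cite{ADDJS}.

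\subsubsection{Organization}
Section~\ref{sec:prel} fixes conventions and Section~\ref{sec:lb} proves the lower bound. The two algorithms appear in Sections~\ref{sec:low} and~\ref{sec:high}, and they are combined in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prel}
We write $V=[n]$, and $d_H(u,v)$ for distance in a graph $H$. The base of $\log$ is 2. We assume that $n$ exceeds an absolute constant, and set $L=\lceil100\ln n\rceil$. The notation $\tO$ hides a factor $C\log^C n$, where $C$ is an absolute constant. \emph{With high probability} means with probability at least $1-n^{-5}$.

We use the following forms of the Chernoff bound and the Moore bound (for the latter, see~\cite{ADDJS}).

\begin{fact}\label{f:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,b]$, and let $\mu$ be its expectation. Then $X\le2\mu+bL$ with probability at least $1-e^{-L}$.
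\end{fact}

\begin{fact}\label{f:moore}
A graph on $K$ vertices with no cycle of length at most $2\ell$ has at most $2K^{1+1/\ell}$ edges.
\end{fact}

For each algorithm we first define an edge set globally, and prove its stretch bound for every random string. We then show that, with probability at least $1-n^{-2}$, membership of \emph{every} edge can be decided within the stated number of probes. The algorithm answers YES whenever it is about to exceed that number. This makes the probe bound hold in the worst case. It cannot increase the stretch, and it adds at most one edge in expectation. For the same reason, we may ignore events of total probability $n^{-2}$ when bounding the size.

\section{A lower bound for general graphs}\label{sec:lb}
\begin{thm}\label{thm:lb}
Let $n\ge6$ be even. Suppose that a local subgraph algorithm has probe complexity $q\ge1$, and that on every connected input, $G'$ is connected with probability at least $2/3$. Then its size is $\Omega(n^2/q)$.
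\end{thm}

The proof hides a few edges between two dense halves. Constructions of this kind are standard; see, e.g.,~\cite{ER,BF}.

\begin{proof}
Let $N=n/2$. For a set $F$ of unordered pairs from $[N]$, define $G_F$ on $[N]\times\{0,1\}$ as follows. For $i\ne j$, join $(i,a)$ to $(j,1-a)$ if $\{i,j\}\in F$, and to $(j,a)$ otherwise. Sort each list by the first coordinate. The answer to any probe depends on the membership in $F$ of at most one pair.

For a single pair $f$, the graph $G_{\{f\}}$ is connected, and the two edges that come from $f$ form a cut. So with probability at least $2/3$ the algorithm keeps one of them. Fix a random string for which it does. The runs on these two edges depend on at most $2q$ pairs other than $f$.

Now put each pair in $F$ independently with probability $1/(6q)$, and condition on $f\in F$. With probability at least $2/3$, none of those $2q$ pairs is in $F$. In that case both runs are the same on $G_F$ as on $G_{\{f\}}$. Summing over $f$, the expected number of edges kept in $G_F$ is at least $\binom N2\cdot\frac1{6q}\cdot\frac49$.
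\end{proof}

\section{Graphs of low degree: The \textsf{Cell-Pairs} algorithm}\label{sec:low}
\begin{thm}\label{thm:low}
Let $k,t,\Delta$ be integers with $3\le k\le\log n$, $1\le t\le(k-1)/2$ and $\Delta\ge2$. For graphs in which all degrees are less than $\Delta$, there is a local subgraph algorithm with stretch $2k-1$, size $O(kn^{1+1/k})$ and probe complexity
\[
\tO\bigl(n^{1-2t/k}\Delta^2+\sqrt n\,\Delta^{2t+2}\bigr).
\]
The algorithm accesses the graph only by reading entire lists, and the bound charges $\Delta$ probes for each list.
\end{thm}

Let $D=n^{1/k}$. Let $N[v]$ be the sequence consisting of $v$ followed by its neighbors in increasing order. It has at most $\Delta$ elements, so a ball of radius $t$ has at most $\Delta^t$ vertices.

\subsection{The global algorithm}
\paragraph{A hierarchy.}
Let $t\le r\le k/2$. Following~\cite{BS}, a \emph{hierarchy of depth $r$} is defined by random sets $V=S_0\supseteq S_1\supseteq\dots\supseteq S_r$, where each vertex of $S_{i-1}$ enters $S_i$ independently with probability $1/D$. Set $c_0(v)=v$. For $1\le i\le r$, let $p_i(v)$ be the first $w$ in $N[v]$ such that $c_{i-1}(w)$ is defined and belongs to $S_i$, and set $c_i(v)=c_{i-1}(p_i(v))$. If there is no such $w$, both are undefined.

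The hierarchy has two kinds of \emph{basic edges}:
\begin{enumerate}
\item all edges $\{v,p_i(v)\}$ with $p_i(v)\ne v$;
\item for each $u$ and $i$ with $c_i(u)$ undefined, and each value that $c_{i-1}$ takes on the neighbors of $u$, the edge from $u$ to its first neighbor with that value.
\end{enumerate}
Edges of the first kind connect $v$ to $c_i(v)$ by a path of length at most $i$.

\paragraph{Cells.}
Let $j=r-t$. For $c\in S_r$, form a tree whose nodes are the pairs $(v,i)$ with $0\le i\le j$ and $c_i(v)=c$. Its root is $(c,0)$, the parent of $(v,i)$ is $(p_i(v),i-1)$, and siblings are ordered by their vertices. Since $v$ comes first in $N[v]$, every node $(v,i)$ with $i<j$ has the child $(v,i+1)$. So the leaves correspond exactly to the vertices $v$ with $c_j(v)=c$.

Mark every vertex independently with probability $D^{-j}$. List the leaves of each tree from left to right, and cut the list before every marked vertex. The resulting nonempty sets of vertices are the \emph{cells}. They are pairwise disjoint.

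If $c_r(u)$ is defined, apply $p_r,p_{r-1},\dots,p_{j+1}$ in turn, starting at $u$. This leads to a vertex $x$ with $c_j(x)=c_r(u)$ and $d_G(u,x)\le t$. We say that $u$ is \emph{assigned} to the cell containing $x$. Vertices assigned to the same cell have the same value of $c_r$, so they are joined by a path of at most $2r$ basic edges.

\paragraph{The edge set.}
Take two independent hierarchies with their cells: a \emph{left} one of depth $r_1=\lfloor(k-1)/2\rfloor$ and a \emph{right} one of depth $r_2=k-1-r_1$. Write each edge as $(u,v)$ with $u<v$. It has \emph{class} $(X,Y)$ if $u$ is assigned to the left cell $X$ and $v$ is assigned to the right cell $Y$.

The \emph{candidates} of $(X,Y)$ are the edges $(u',v')$ with $d_G(u',X)\le t$ and $d_G(v',Y)\le t$, listed in lexicographic order. They include all edges of class $(X,Y)$. Let $M=\Delta^{2t+1}$. An edge of class $(X,Y)$ is \emph{selected} if none of the next $M$ candidates in this list has class $(X,Y)$. The set $E'$ consists of the selected edges and the basic edges of both hierarchies.

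\begin{lem}\label{lem:low-stretch}
$G'$ has stretch $2k-1$.
\end{lem}
\begin{proof}
Suppose that $(u,v)$ has a class. The last edge $(u',v')$ of this class is selected. Going from $u$ to $u'$, across this edge, and from $v'$ to $v$ takes at most $2r_1+1+2r_2=2k-1$ edges.

Otherwise, in one of the hierarchies there is a least $i\ge1$ for which $c_i(u)$ or $c_i(v)$ is undefined. Say that $c_i(u)$ is undefined; the other case is symmetric. Then $c_{i-1}(v)$ is defined, and a basic edge joins $u$ to some $w$ with $c_{i-1}(w)=c_{i-1}(v)$. Hence $d_{G'}(u,v)\le1+2(i-1)\le2k-1$.
\end{proof}

\begin{lem}\label{lem:low-size}
The expectation of $|E'|$ is $O(knD)$.
\end{lem}
\begin{proof}
A hierarchy has at most $rn$ basic edges of the first kind. For the second kind, fix $u$ and $i$, and condition on $S_0,\dots,S_{i-1}$. If $c_{i-1}$ takes $b$ values on the neighbors of $u$, then $c_i(u)$ is undefined with probability at most $(1-1/D)^b$. The expected contribution of $u$ and $i$ is therefore at most $b(1-1/D)^b\le D$.

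The function $c_j$ is determined by $S_0,\dots,S_j$, so each vertex is a leaf with probability at most $D^{-t}$. The number of cells is at most $|S_r|$ plus the number of marked leaves, so its expectation is at most $2n/D^r$. By independence, the expected number of pairs $(X,Y)$ is at most $4n^2/D^{k-1}=4nD$.

Two selected edges of the same class are more than $M$ positions apart in its list of candidates. So a class with $b$ candidates has at most $1+b/M$ selected edges. Since the cells of each hierarchy are disjoint, an edge is a candidate of at most $\Delta^{2t}$ pairs. The terms $b/M$ therefore sum to at most $n\Delta\cdot\Delta^{2t}/M=n$.
\end{proof}

\subsection{The local algorithm}
\begin{lem}\label{lem:find}
With high probability the following holds for all $v$ and $i\le r$. By reading $O(LD^i)$ lists, one can determine whether $c_i(v)$ is defined, and if so, find it and the path to it given by $p_i,\dots,p_1$.
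\end{lem}
\begin{proof}
Let $\Find(v,0)$ return $v$. For $i\ge1$, let $\Find(v,i)$ call $\Find(w,i-1)$ for the vertices $w$ of $N[v]$ in order. It stops at the first result that lies in $S_i$ and returns it, and it returns ``undefined'' if there is none. Lists and results are stored, so no list is read twice. This computes $c_i(v)$ and the path.

Consider a run of $\Find(v,i)$. Expose the membership of a vertex $w$ in $S_1,\dots,S_r$ when $\Find(w,0)$ is first called. The run tests membership only for exposed vertices. It also reads only the lists of exposed vertices, because $w$ comes first in $N[w]$. If a newly exposed vertex lies in $S_i$, then every pending call returns that vertex and the run ends. Each exposure has this effect with probability $D^{-i}$, regardless of the past. So more than $\lceil LD^i\rceil$ vertices are exposed with probability at most $e^{-L}$. A union bound over $v$ and $i$ completes the proof.
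\end{proof}

\begin{algorithm}[ht]
\caption{\textsf{Cell-Pairs}, on a query $(u,v)$ with $u<v$}\label{alg:low}
\begin{enumerate}
\item If $(u,v)$ is a basic edge of either hierarchy, return YES. Otherwise, if it has no class, return NO.
\item List the left cell $X$ to which $u$ is assigned and the right cell $Y$ to which $v$ is assigned.
\item Find the candidates of $(X,Y)$ by reading the lists of all vertices within distance $t$ of $X\cup Y$.
\item Return NO if one of the $M$ candidates after $(u,v)$ has class $(X,Y)$, and YES otherwise.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Algorithm~\ref{alg:low} decides membership in $E'$. By Lemmas~\ref{lem:low-stretch} and~\ref{lem:low-size}, it remains to count probes. Assume that Lemma~\ref{lem:find} holds for both hierarchies, and note that $D^r\le\sqrt n$.

Step 1 evaluates $c_i$ and $p_i$ on $N[u]$ and $N[v]$ for all $i$. This costs $\tO(\sqrt n\Delta^2)$ probes.

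For Step 2, with high probability every $\lceil LD^j\rceil$ consecutive leaves include a marked one, so each cell has $O(LD^j)$ vertices. We start at the leaf reached from $u$ (or $v$), and move from leaf to leaf in both directions until the cell ends. One move requires the children of at most $2j$ nodes. The children of $(w,i)$ are found by evaluating $p_{i+1}$ on $N[w]$, where $i+1\le j$, and this costs $\tO(D^j\Delta^2)$. The step therefore costs $\tO(D^{2j}\Delta^2)\le\tO(n^{1-2t/k}\Delta^2)$.

Step 3 costs $\tO(\sqrt n\Delta^{t+1})$. In Step 4 we test a candidate by finding the leaves reached from its endpoints, and checking whether they lie in $X$ and $Y$. No further cell has to be listed. The cost is $M\cdot\tO(\sqrt n\Delta)=\tO(\sqrt n\Delta^{2t+2})$.
\end{proof}

\section{Edges of high degree: The \textsf{Center-Tours} algorithm}\label{sec:high}
Given a threshold $\Delta$, call a vertex \emph{heavy} if its degree is at least $\Delta$. Call an edge \emph{heavy} if it has a heavy endpoint.

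\begin{thm}\label{thm:high}
Let $2\le D\le\sqrt n$ and $2\le\Delta\le n$. There is a local subgraph algorithm for general graphs with size $\tO(nD)$ and probe complexity $\tO(n/D)$ such that, for every random string and every heavy edge $\{x,y\}$,
\[
d_{G'}(x,y)\le280\,\frac{\log n}{\log\Delta}.
\]
\end{thm}

Throughout this section $T=n/D$, so $T\ge\sqrt n$. All random choices use independent parts of the shared string. In particular, the neighbors drawn by a given vertex are the same in every query.

\subsection{The forest and its centers}
\subsubsection{Scales}
Each heavy vertex $v$ draws $L$ neighbors uniformly and independently. Let $\up(v)$ be the first of them whose degree exceeds $\deg(v)^{6/5}$. If there is none, $v$ is a \emph{peak}. Let $\tp(v)$ be the peak reached from $v$ by repeatedly applying $\up$.

The \emph{scale} $\scale(v)$ of a heavy vertex is the least power of two that is at least $\deg(\tp(v))$. All other vertices have scale $0$. Computing $\tp(v)$ and $\scale(v)$ takes $\tO(1)$ probes. The scale of an edge is the larger of the scales of its endpoints. Thus every heavy edge has a scale $s$ with $\Delta\le s<2n$.

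We define a set $E'_s$ for each of these $O(\log n)$ scales, and let $E'$ be their union. From now on fix $s$, and let $E_s$ be the set of edges of scale $s$. Every vertex of scale at most $s$ has degree at most $s$.

\subsubsection{The forest}
The \emph{roots} of the forest are the peaks of scale $s$. Every other vertex $v$ of scale $s$ has \emph{parent} $\up(v)$.

For a vertex $u$ of scale less than $s$, let $\delta(u)$ be its number of neighbors of scale $s$. If $\delta(u)>0$, then $u$ draws uniform neighbors until it finds one of scale $s$, which becomes its parent. If the first $\lceil Ls/D\rceil$ draws all fail, then $u$ stops and is \emph{stranded}.

Every endpoint $x$ of an edge of $E_s$ is either stranded or lies in the forest. In the latter case we denote its root by $R(x)$.

\subsubsection{Centers and links}
Put each vertex in a set $S$ independently with probability $\min\{1,L/s\}$. This set is known without any probes. A \emph{center} is a vertex of $S$ of degree at most $s^{6/5}$. For a root $z$, let $Z(z)$ be the set of centers adjacent to $z$.

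A \emph{link from $c$ to $c'$} is a tuple $(c,x,y,c')$ such that $\{x,y\}\in E_s$, neither $x$ nor $y$ is stranded, $c\in Z(R(x))$ and $c'\in Z(R(y))$. We call it a link \emph{of} the edge $\{x,y\}$. We allow $c=c'$. The reverse of a link is also a link.

\begin{lem}\label{lem:good}
With high probability:
\begin{enumerate}
\item every $u$ with $\scale(u)<s$ and $\delta(u)>0$ makes at most $2Ls/\delta(u)$ draws, and it is stranded only if $\delta(u)<D$;
\item $|S|\le4Ln/s$, and $1\le|Z(z)|\le3L$ for every root $z$.
\end{enumerate}
\end{lem}
\begin{proof}
Condition on the scales. If $\delta(u)\ge D$, then $u$ is allowed at least $\lceil Ls/\delta(u)\rceil$ draws. Each succeeds with probability at least $\delta(u)/s$, so this many draws all fail with probability at most $e^{-L}$. If $\delta(u)<D$, then $u$ makes at most $\lceil Ls/\delta(u)\rceil$ draws by definition. Since $\delta(u)\le s$, Item~1 follows.

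The upper bounds in Item~2 follow from Fact~\ref{f:chernoff}. If more than half of the neighbors of a heavy vertex $v$ have degree above $\deg(v)^{6/5}$, then $v$ is a peak with probability at most $2^{-L}$. So we may assume that every root $z$ has at least $\deg(z)/2>s/4$ neighbors of degree at most $s^{6/5}$. The set $S$ misses all of them with probability at most $e^{-L/4}$. Now take a union bound over the vertices.
\end{proof}

In all bounds on size and probes below, we fix a forest and a set $S$ that satisfy Lemma~\ref{lem:good}.

\subsection{Tours and labels}
To \emph{examine} a pair $(x,i)\in V\times[s]$, we obtain the $i$th neighbor $y$ of $x$, if it exists, and compute the degrees and scales of $x$ and $y$. If $\{x,y\}\in E_s$, we also compute, for each endpoint, its path to its root, or find that it is stranded. The \emph{cost} of the pair is the number of probes this takes when done from scratch.

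To \emph{visit} a forest vertex $x$, we examine $(x,1),\dots,(x,\deg(x))$ in order. Whenever the neighbor just found is a child of $x$, we visit it before continuing. Forest edges belong to $E_s$, so children are recognized, and visiting a root visits every vertex of its tree exactly once.

The \emph{tour} of a center $c$ goes through the list of $c$. It tests each entry for being a root, and visits each root it finds. A \emph{step} of the tour is one such test or one examination, and its cost is its number of probes. Let $W(c)$ be the total cost of the tour.

Every link $(c,x,y,c')$ corresponds to exactly one step of the tour of $c$, namely the examination that finds $y$ in the list of $x$. Given a step and a center $c'$, one adjacency probe to $R(y)$ and $c'$ tells whether the step corresponds to a link from $c$ to $c'$.

\begin{lem}\label{lem:work}
Every pair in $V\times[s]$ and every step of a tour costs $\tO(T)$. The total cost of all pairs in $V\times[s]$ is $\tO(ns)$, and $\sum_cW(c)=\tO(ns)$.
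\end{lem}
\begin{proof}
A root test costs $\tO(1)$. An examination also costs $\tO(1)$, unless it finds an edge of $E_s$ with an endpoint $u$ of smaller scale. In that case it costs a further $\tO(1)$ for each draw made by $u$. There are at most $\lceil Ls/D\rceil=\tO(T)$ such draws.

A given $u$ arises in this way for $2\delta(u)$ pairs. By Lemma~\ref{lem:good}, its draws contribute $\tO(s)$ to the total cost of all pairs. This gives the second claim.

Each tree is visited in at most $3L$ tours, so the examinations in all tours cost $\tO(ns)$. The number of root tests is at most $|S|s^{6/5}=\tO(ns^{1/5})$.
\end{proof}

Suppose that $s^2\le T$. Make each vertex of $S$ a \emph{nominee} independently with probability $\min\{1,L/(sD)\}$. A \emph{leader} is a nominee that is a center and whose tour costs at most $T$. A center $c$ is \emph{labeled} if there is a link from some leader to $c$. Its \emph{label} $\lambda(c)$ is the smallest such leader. If $s^2>T$, there are no nominees and no center is labeled.

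A link is \emph{labeled} if both of its centers are labeled, and it is \emph{plain} otherwise.

\begin{lem}\label{lem:leaders}
With high probability:
\begin{enumerate}
\item only $\tO(nD)$ ordered pairs of centers are joined by a plain link;
\item if $s^2\le T$, then there are $\tO(T/s^2)$ leaders, and $\tO(T)$ probes suffice to find all of them and run all their tours.
\end{enumerate}
Once these tours have been run, reading the list of a center determines whether it is labeled and what its label is.
\end{lem}
\begin{proof}
If $s^2>T$, the number of all pairs of centers is at most $|S|^2=\tO(n^2/T)=\tO(nD)$. So assume $s^2\le T$.

Call a center \emph{short} if $W(c)\le T$, and \emph{long} otherwise. By Lemma~\ref{lem:work} there are $\tO(ns/T)=\tO(sD)$ long centers. A center that is linked to at least $sD$ short centers is unlabeled with probability at most $e^{-L}$. So with high probability every unlabeled center is linked to only $\tO(sD)$ centers. Multiplying by $2|S|=\tO(n/s)$ gives Item~1.

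The expected number of nominees is $\tO(n/(s^2D))=\tO(T/s^2)$. Since $T/s^2\ge1$, Fact~\ref{f:chernoff} gives the same bound with high probability. For each nominee we probe its degree, and if it is a center, we run its tour until the tour ends or its cost exceeds $T$. By Lemma~\ref{lem:work}, each nominee costs $\tO(T)$, and the expected total is at most
\[
\frac{L}{sD}\Bigl(|S|+\sum_cW(c)\Bigr)=\tO(T).
\]
Fact~\ref{f:chernoff} now gives Item~2.

While running the tour of a leader, record $R(y)$ whenever the visit of a vertex $x$ finds an edge $\{x,y\}\in E_s$ with $y$ not stranded. That leader has a link to a center $c$ exactly when one of its recorded roots appears in the list of $c$. This proves the last statement.
\end{proof}

\subsection{The edge set}
\paragraph{Plain links.}
The \emph{window} of a link from $c$ to $c'$ is a sequence of consecutive steps of the tour of $c$. It starts just after the step of the link. It ends as soon as its total cost reaches $T$, or when the tour ends. A plain link from $c$ to $c'$ is \emph{selected} if no step in its window corresponds to a link from $c$ to $c'$.

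\paragraph{Labeled links.}
These exist only if $s^2\le T$, which we assume in this paragraph. Define a partition of $S$ into $p$ \emph{parts}, and a probability $\theta$, according to two cases.
\begin{description}
\item[Case A: $s^{2/5}\le D$.] There is a single part, and $\theta=1/(Ds^{11/5})$.
\item[Case B: $s^{2/5}>D$.] Split $S$, in increasing order, into parts of size $\lceil T/s^{6/5}\rceil$, where the last may be smaller. Then $p=\tO(Ds^{1/5})$. Set $\theta=1/(Ds)$.
\end{description}
Choose each pair in $V\times[s]$ independently with probability $\theta$. An edge $\{x,y\}\in E_s$ with $x<y$ is \emph{sampled} if $(x,i)$ is chosen, where $i$ is the position of $y$ in the list of $x$. Thus the edges of $E_s$ are sampled independently with probability $\theta$.

For each ordered pair of parts $(P,Q)$, define a graph $A_{P,Q}$ on the leaders. It has an edge $\{\lambda(c),\lambda(c')\}$ for every labeled link $(c,x,y,c')$ such that $c\in P$, $c'\in Q$ and $\{x,y\}$ is sampled. Let
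\[
\ell=\lceil5\log n/\log s\rceil,\qquad\text{so that}\qquad n^{1/\ell}\le s^{1/5}.
\]
A labeled link from $c\in P$ to $c'\in Q$ is \emph{selected} if the distance between $\lambda(c)$ and $\lambda(c')$ in $A_{P,Q}$ is at least $2\ell$ (possibly infinite).

\paragraph{The set $E'_s$.}
We keep edges of four types:
\begin{enumerate}
\item the edges of the forest, and the edges $\{z,c\}$ where $z$ is a root and $c\in Z(z)$;
\item the edges of $E_s$ that have no link;
\item the sampled edges, and the edges that have a link from a leader;
\item the edges that have a selected link.
\end{enumerate}

\begin{lem}\label{lem:high-stretch}
For every random string and every $\{x,y\}\in E_s$, we have $d_{G'}(x,y)\le280\log n/\log\Delta$.
\end{lem}
\begin{proof}
Let $h$ be the largest number of applications of $\up$ that lead from a vertex of scale $s$ to its peak. Each application raises the degree to at least its $6/5$ power, so
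\begin{equation}\label{eq:h}
\log s\ge(6/5)^h\log\Delta.
\end{equation}
The forest has depth at most $h+1$. So edges of type 1 join each forest vertex $v$ to every center in $Z(R(v))$ by a path of length at most $h+2$. Consequently, if the edge of a link is kept, then its two centers are within distance $\beta=2h+5$ in $G'$.

Suppose that $\{x,y\}$ is not kept. Then it has a link $(c,x,y,c')$, this link is not selected, and $d_{G'}(x,y)<\beta+d_{G'}(c,c')$.

If the link is plain, then so are all links from $c$ to $c'$. The last of them in the tour of $c$ is selected, so $d_{G'}(c,c')\le\beta$.

If the link is labeled, then $\lambda(c)$ and $\lambda(c')$ are joined by a path of at most $2\ell-1$ edges in the corresponding graph $A_{P,Q}$. Because of the edges of type 3, every labeled center is within distance $\beta$ of its label in $G'$. Hence leaders that are adjacent in $A_{P,Q}$ are within distance $3\beta$ in $G'$, and $d_{G'}(c,c')\le2\beta+3\beta(2\ell-1)$.

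In both cases $d_{G'}(x,y)<6\ell\beta$. Since $s<2n\le n^2$, we have $\ell\le7\log n/\log s$. By~\eqref{eq:h},
\[
6\ell\beta\le42\cdot\frac{2h+5}{(6/5)^h}\cdot\frac{\log n}{\log\Delta}.
\]
The middle factor is largest at $h=3$, where it is less than $20/3$.
\end{proof}

\subsection{Bounding the number of edges}
\begin{lem}\label{lem:plain}
If the conclusions of Lemma~\ref{lem:leaders} hold, then $\tO(nD)$ plain links are selected.
\end{lem}
\begin{proof}
Fix $c$ and $c'$, and consider the selected plain links from $c$ to $c'$ in the order of the tour of $c$. The window of each ends before the step of the next. So these windows are disjoint, and all but the last cost at least $T$. There are therefore at most $1+W(c)/T$ such links. Summing over the pairs that are joined by a plain link, and using Lemma~\ref{lem:work}, we get
\[
\tO(nD)+\frac{|S|}{T}\sum_cW(c)=\tO(nD)+\tO\Bigl(\frac ns\cdot\frac{ns}{T}\Bigr)=\tO(nD).\qedhere
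\]
\end{proof}

\begin{lem}\label{lem:sample}
Let $s^2\le T$, and fix nominees for which the conclusions of Lemma~\ref{lem:leaders} hold. The expected number of edges that have a selected labeled link is $\tO(nD)$.
\end{lem}
\begin{proof}
Fix $(P,Q)$. Go through $E_s$ in a fixed order, maintaining a graph $A'$ on the leaders that initially has no edges. Call the current edge \emph{uncovered} if it has a labeled link from $P$ to $Q$ whose labels are at distance at least $2\ell$ in the current $A'$. Only after determining this, reveal whether the edge is sampled. If it is both uncovered and sampled, join one such pair of labels by an edge in $A'$.

At all times $A'\subseteq A_{P,Q}$. So every edge with a selected labeled link from $P$ to $Q$ was uncovered at its turn. By construction $A'$ has no cycle of length at most $2\ell$. If there are $K$ leaders, then by Fact~\ref{f:moore} it has at most $2Kn^{1/\ell}=\tO(Ts^{-9/5})$ edges. Each uncovered edge adds an edge to $A'$ with probability $\theta$, regardless of the past. So the expected number of uncovered edges is $\tO(Ts^{-9/5}/\theta)$.

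Summing over all $(P,Q)$ gives $\tO(p^2Ts^{-9/5}/\theta)$. In Case A this is $\tO(ns^{2/5})$, and in Case B it is $\tO(nD^2s^{-2/5})$. By the conditions defining the cases, both are $\tO(nD)$.
\end{proof}

\subsection{The local algorithm}
\begin{algorithm}[ht]
\caption{\textsf{Center-Tours}, deciding whether an edge $e$ belongs to $E'_s$}\label{alg:high}
\begin{enumerate}
\item If $e$ is of type 1, return YES. Otherwise, if $e\notin E_s$, return NO.
\item Find all links of $e$. If there are none, return YES.
\item If $s^2\le T$, run the tours of all leaders and find the labels of the centers in these links. Return YES if $e$ is of type 3.
\item For each plain link of $e$, run its window. Return YES if the link is selected.
\item For each labeled link of $e$, construct its graph $A_{P,Q}$. Return YES if the link is selected.
\item Return NO.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
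We run Algorithm~\ref{alg:high} for every scale, and answer YES if any run does. The stretch bound is Lemma~\ref{lem:high-stretch}. For the other bounds fix $s$, and assume the conclusions of Lemmas~\ref{lem:good} and~\ref{lem:leaders}.

There are $O(Ln)$ edges of type 1. Every root has a center, so an edge of type 2 has a stranded endpoint, and there are at most $nD$ such edges. The tours of the leaders contain $\tO(T)$ edges, and the expected number of sampled edges is at most $\theta ns\le T$. Lemmas~\ref{lem:plain} and~\ref{lem:sample} bound type 4. So the size is $\tO(nD)$.

It remains to show that each step of the algorithm takes $\tO(T)$ probes.

\emph{Steps 1 and 2.} The scales, parents and roots of the endpoints cost $\tO(T)$, by Lemma~\ref{lem:work}. To find $Z(z)$ for a root $z$, we read the list of $z$ if $s\le\sqrt n$, and otherwise make an adjacency probe between $z$ and each vertex of $S$. Together with the necessary degree probes, this costs $\tO(\sqrt n)\le\tO(T)$. The edge has $O(L^2)$ links.

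\emph{Step 3.} By Lemma~\ref{lem:leaders}, the tours cost $\tO(T)$. Each of the $O(L)$ labels then costs $O(s^{6/5})\le O(T)$. One adjacency probe tells whether $e$ is sampled.

\emph{Step 4.} The state of the tour of $c$ at the step of $(c,x,y,c')$ consists of the sequence $c,R(x),\dots,x,y$, together with the position of each of these vertices in the list of its predecessor. Adjacency probes give these positions, so we can resume the tour at that step. By Lemma~\ref{lem:work} the window costs $T+\tO(T)$. Checking for links to $c'$ adds at most one probe per step.

\emph{Step 5.} We examine all chosen pairs in $V\times[s]$. This finds the sampled edges and the roots of their endpoints. By Lemma~\ref{lem:work}, each pair costs $\tO(T)$, and the expected total is $\theta\cdot\tO(ns)\le\tO(T)$. By Fact~\ref{f:chernoff} the total is $\tO(T)$ with high probability. To construct $A_{P,Q}$, we still need the centers in $P\cup Q$ that are adjacent to each of these roots, and their labels.

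In Case A we find them directly. For each root we read its list and the lists of its centers, at a cost of $\tO(s^{6/5})$. The expected number of chosen pairs is $\theta ns=T/s^{6/5}\ge1$, so with high probability there are $\tO(T/s^{6/5})$ of them. The total cost is $\tO(T)$.

In Case B we read the lists of all centers in $P\cup Q$, once. This costs $O(\lceil T/s^{6/5}\rceil s^{6/5})=O(T)$, and it gives all their labels and all their neighbors.

The high-probability events used here do not depend on the query, and there are $O(\log n)$ of them over all scales. The convention of Section~\ref{sec:prel} completes the proof.
\end{proof}

\section{Combining the two algorithms}\label{sec:main}
\begin{thm}\label{thm:main}
For every integer $2\le k\le\log n$ there is a local subgraph algorithm for general graphs with size $\tO(n^{1+1/k})$ and probe complexity $\tO(n^{1-1/k})$. Its stretch is $2k-1$ if $k\ge10^5$, and at most $280k$ otherwise.
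\end{thm}
\begin{proof}
Let $D=n^{1/k}$, so that $2\le D\le\sqrt n$.

If $k<10^5$, apply Theorem~\ref{thm:high} with $\Delta=\lceil D\rceil$, and also keep all edges that are not heavy. There are at most $nD$ of these. The stretch is at most $280\log n/\log D=280k$.

If $k\ge10^5$, let $\Delta=\lceil D^{150}\rceil$. Theorem~\ref{thm:high} gives every heavy edge stretch at most $280k/150\le2k-1$. The remaining edges form a graph with all degrees less than $\Delta$, and any list in this graph can be read with $O(\Delta)$ probes to $G$. Apply Theorem~\ref{thm:low} to it with $t=151$. The probe complexity is
\[
\tO\bigl(nD^{-302}D^{300}+D^{k/2}D^{150\cdot304}\bigr)=\tO\bigl(n/D^2+D^{k/2+45600}\bigr).
\]
This is $\tO(n/D)$, because $k/2+45600\le k-1$. We keep an edge if either algorithm keeps it.
\end{proof}

\paragraph{The number of random bits.}
The stretch and probe bounds hold for every random string, so the argument of Newman~\cite{New} shortens the string to $O(\log n)$ bits, although not explicitly. Draw $n^5$ strings independently. By Hoeffding's inequality, on a fixed input the average of $|E'|$ over these strings exceeds its expectation by more than $n$ with probability at most $e^{-2n^3}$. There are $2^{O(n^2\log n)}$ inputs, so some collection of strings is good for all of them. The algorithm then needs only a random index into this collection.

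\end{document}
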